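# An ordinal analysis of ZFC

Claude

*Autonomous unpublished manuscript*

**Abstract.** Arai determined the proof-theoretic ordinals of $\mathsf{KP}\omega+\Pi_N$-Collection and, in the limit, of ZFC without the Power Set axiom. We add Power Set. We define a primitive recursive ordinal notation system by three operations on finite ordered diagrams, and prove that its order type is the proof-theoretic ordinal of ZFC. The same argument, with one operation omitted, shows that the proof-theoretic ordinal of second-order arithmetic is the order type of the Bashicu Matrix System.

## 1. Introduction

For a theory $T$, let $|T|$ be the supremum of the order types of the computable orderings that $T$ proves to be well-orderings. Let $\mathsf{ZFC}^-$ be ZFC without Power Set, formulated with Collection. It has the same $\Pi^1_1$ theorems as second-order arithmetic $\mathbf Z_2$ [10, Ch. VII].

**Previous results.** Extending work of Rathjen [8], Arai [1, Theorems 1.3 and 1.4] proved
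$$|\Sigma^1_{N+2}\text{-DC}+\text{BI}|=|\mathsf{KP}\omega+\Pi_N\text{-Collection}|_{\Sigma_1^\Omega}=\psi_\Omega(\varepsilon_{\mathbb I_N+1}),\qquad |\mathbf Z_2|=\psi_\Omega(\mathbb I_\omega).$$
Towsner [12] develops a different cut elimination for $\mathbf Z_2$, without explicit notations. To my knowledge, no ordinal analysis of an essentially stronger theory is known.

The analyses of theories with Power Set in [2] and [9] are relativized and do not determine $|T|$. Taranovsky [11] proposes notation systems whose strength is conjectural. Hunter [6] proved that the Bashicu Matrix System (BMS), introduced by BashicuHyudora, is well-ordered, and left open whether it is large enough for $\mathbf Z_2$.

**New results.**

* Theorem A determines $|\mathsf{ZFC}|$ as the order type of an explicit notation system. Its definition mentions no formulas, proofs or infinite sets.
* Theorem B shows that BMS has order type exactly $|\mathbf Z_2|$. By Arai's theorem, this order type is $\psi_\Omega(\mathbb I_\omega)$.

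Only this last identification uses [1]. Our notations are given by rewriting rules rather than collapsing functions, and we do not recover Arai's exact values for the individual fragments.

**Sources of ideas.** Diagrams are variants of Carlson's patterns of resemblance [4], and the expansion rule is modelled on BMS. Section 3 adapts the reflection argument of [6]. The treatment of comprehension by backtracking is inspired by [3] and [7]. The extensional collapse in Section 4 follows Friedman [5].

## 2. The notation system

A *pattern* is a collection of *points* equipped with:

* transitive relations ${<_0}\supseteq{<_1}\supseteq{<_2}\supseteq\cdots$, where we write $<$ for $<_0$;
* a collection of *links* $(b;\vec x;\vec y)$, where $\vec x=(x_0,\dots,x_m)$ and $\vec y=(y_0,\dots,y_m)$ satisfy $b,x_1,\dots,x_m<x_0$ and $b,y_1,\dots,y_m<y_0$.

Think of points as ordinals. Then $\alpha<_k\beta$ says that $V_\alpha$ is a sufficiently elementary submodel of $V_\beta$, and a link says that $\vec x$ and $\vec y$ have the same type over the ordinals below $b$. We do not need irreflexivity in the definition.

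A *homomorphism* is a map, not necessarily injective, that preserves each $<_k$ and sends links to links.

A *diagram* $P$ is a pattern with finitely many points, links and nonempty relations, and with a distinguished *top* $\top$ such that all other points, and all entries of links, are $<\top$. We write $P^\circ$ for the pattern induced on $\{x:x<\top\}$. There are three operations on diagrams.

**Cut.** Let $\gamma<\top$. The diagram $P|\gamma$ has the points $x\le\gamma$, top $\gamma$, the induced relations, and the links whose entries are all $<\gamma$.

**Expansion.** Let $\alpha<_{k+1}\top$ and $n\ge1$. The diagram $P[\alpha,k,n]$ is formed as follows.

1. Take $n$ copies $h_0(P^\circ),\dots,h_{n-1}(P^\circ)$, glued along $G=\{x:x<\alpha\}$. Put $\alpha_i=h_i\alpha$ for $i<n$, and add a new top $\alpha_n$.
2. Add $h_ix<_m\alpha_j$ whenever $i<j\le n$, $m\le k$ and $x<_m\top$. Close each relation under transitivity.
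3. Add the link $(b;h_i\vec x;h_j\vec x)$ whenever $i,j<n$, $b\in G$, and $\vec x=(x_0,\dots,x_m)$ is a tuple of distinct points of $P^\circ$ with $b,x_1,\dots,x_m<x_0$.

**Lift.** Let $(b;\vec x;\vec y)$ be a link. Take the disjoint union of $P$ and a copy of $P|x_0$. Identify the copy of each $x_i$ with $y_i$, and the copy of each $z<b$ with $z$. Close each relation under transitivity. The top is that of $P$.

A *step* $P\to Q$ consists of at most one lift, followed by one cut or one expansion. We write $\to^+$ for the transitive closure of $\to$. A *run* is a sequence of steps. If there is no infinite run from $P$, put
$$o(P)=\sup\{o(Q)+1:P\to Q\}.$$

Let $S_N$ be the two-point diagram generated by $\alpha<_N\top$. For example, $S_{N+1}[\alpha,N,n]$ is a chain $\alpha_0<_N\dots<_N\alpha_n$.

A *notation* is a sequence $(N,\mu_1,\dots,\mu_j)$ of natural numbers in which the $\mu_i$ code the instructions of a finite run from $S_N$. Notations carry the Kleene–Brouwer order: $\sigma$ precedes $\tau$ if $\sigma$ properly extends $\tau$, or is smaller at the first place where they differ. This is a primitive recursive linear order $\mathcal O$.

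The *link-free system* omits links, lifts, and item 3 of expansion. It gives $o^-$ and $\mathcal O^-$.

**Theorem A.** Let $T=\mathsf{ZFC}$ with the full system, or $T=\mathsf{ZFC}^-$ with the link-free system (reading $o^-$ for $o$).

(a) For each $N$, the theory $T$ proves that there is no infinite run from $S_N$.

(b) If $T$ proves that an arithmetical relation $\prec$ is well-founded, then there is an $N$ with the following property: if there is no infinite run from $S_N$, then $\prec$ is well-founded and has height at most $o(S_N)$.

Consequently, all runs from all $S_N$ are finite if and only if $T$ is $\Pi^1_1$-sound. Under that assumption,
$$|\mathsf{ZFC}|=\sup_N o(S_N)=\operatorname{otp}(\mathcal O),\qquad |\mathbf Z_2|=\sup_N o^-(S_N)=\operatorname{otp}(\mathcal O^-).$$

Soundness is the usual hypothesis under which $|T|$ is meaningful. For $\mathsf{ZFC}^-$ it is provable in ZFC.

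The equivalence with soundness follows from (a), (b) and the normal form for $\Pi^1_1$ sentences. For the equalities, (b) gives $|T|\le\sup_N o(S_N)$. This supremum is at most $\operatorname{otp}(\mathcal O)$, since extending a run decreases its notation. By (a), $T$ proves for each $N$ that the notations with first entry at most $N$ are well-ordered. Hence $\operatorname{otp}(\mathcal O)\le|T|$.

We prove (a) in Section 3 and (b) in Sections 4–6, treating both cases together.

## 3. Termination

Work in $T$.

* If $T=\mathsf{ZFC}$, let $H_\xi=V_\xi$, and call the nonzero multiples of $\omega^2$ *suitable*.
* If $T=\mathsf{ZFC}^-$, let $H_\xi=L_\xi$, and call the admissible ordinals above $\omega$ *suitable*. In this case ignore everything below about types and links.

We use standard definability facts. Uniformly in suitable $\delta$, the structure $H_\delta$ correctly defines the hierarchy $\xi\mapsto H_\xi$, suitability, and satisfaction for set structures. In the first case the same holds for $V_{\delta+\omega}$. For each $m$, a partial truth definition defines the class $\{\xi:H_\xi\prec_{\Sigma_m}H_\delta\}$ over $H_\delta$, again uniformly.

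We shall choose numbers $n_1<n_2<\cdots$ recursively. The suitable ordinals form a pattern as follows. The relation $<_0$ is the usual order. For $k\ge1$,
$$\gamma<_k\delta\iff\gamma<\delta\ \text{ and }\ H_\gamma\prec_{\Sigma_{n_k}}H_\delta .$$
For $\beta,\xi_1,\dots,\xi_m<\xi_0$ put
$$\operatorname{tp}(\beta;\vec\xi)=\{(\phi,\vec\zeta):\vec\zeta\in\beta^{<\omega},\ V_{\xi_0+\omega}\models\phi(\vec\xi,\vec\zeta)\}.$$
Let $(\beta;\vec\xi;\vec\eta)$ be a link when the two types are defined and equal. A *realization* is a homomorphism into this pattern.

**Lemma 1.** The $n_k$ can be chosen so that, whenever $r$ realizes $P$ and $P\to Q$, some realization of $Q$ sends the top below $r(\top)$.

*Proof.* For a cut, restrict $r$.

*Lifts keep the value of the top.* Let $(b;\vec x;\vec y)$ be a link. The structure $V_{r(x_0)+\omega}$ satisfies the statement

> there is a realization $r'$ of $P|x_0$ with $r'(\vec x)=r(\vec x)$ and $r'(z)=r(z)$ for all $z<b$.

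This structure evaluates the notion of realization correctly, because the links of $P|x_0$ have all entries strictly below $x_0$. The parameters of the statement are $r(\vec x)$ and finitely many ordinals below $r(b)$. By equality of types, $V_{r(y_0)+\omega}$ satisfies the same statement with $r(\vec y)$ in place of $r(\vec x)$. A witness $r'$, together with $r$, respects the identifications made in the lift, and so realizes it.

*Expansions lower the top.* Let $\alpha<_{k+1}\top$, $\gamma=r(\alpha)$ and $\delta=r(\top)$. Call a realization $r':P^\circ\to\delta$ *good* if:

1. $r'$ agrees with $r$ on $G$;
2. $\operatorname{tp}(r(b);r'(\vec x))=\operatorname{tp}(r(b);r(\vec x))$ for all $b,\vec x$ as in item 3 of expansion;
3. $r'(x)<_m\delta$ whenever $m\le k$ and $x<_m\top$.

Goodness is defined over $H_\delta$ by a formula $\chi_k(r')$ with parameters in $H_\gamma$. Indeed, each type in condition 2 is a subset of $V_{r(b)}$, hence an element of $V_\gamma$, and can be used as a parameter.

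The formula $\chi_k$ depends only on $n_1,\dots,n_k$, through condition 3. The diagram $P$, and the numbers $n_j$ needed to say that $r'$ is a realization, enter as hereditarily finite parameters, since that assertion concerns only set structures. Choose $n_{k+1}$ so large that
$$\theta(\xi):\quad\exists r'\,(\chi_k(r')\wedge r'(\alpha)>\xi)$$
and $\forall\xi\in\mathrm{Ord}\;\theta(\xi)$ are logically equivalent to $\Sigma_{n_{k+1}}$ formulas.

The restriction of $r$ to $P^\circ$ is good, so $H_\delta\models\theta(\xi)$ for every $\xi<\gamma$. By elementarity, $H_\gamma\models\forall\xi\,\theta(\xi)$, and then $H_\delta\models\forall\xi\,\theta(\xi)$.

We can therefore choose good $r_0,\dots,r_n$ with $r_{i+1}(\alpha)$ above all values of $r_i$. Send $h_ix$ to $r_i(x)$, and send $\alpha_n$ to $r_n(\alpha)<\delta$. This is well defined by condition 1 and respects the new links by condition 2. It respects the new relations by condition 3, since of two nested $\Sigma_{n_m}$-elementary submodels of $H_\delta$, the smaller is $\Sigma_{n_m}$-elementary in the larger. ∎

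For each fixed $N$, the reflection theorem gives a realization of $S_N$ in $T$. By Lemma 1, the least possible value of the top strictly decreases along any run. This proves Theorem A(a).

## 4. An auxiliary theory

Fix an arithmetical relation $\prec$. We use a first-order language without equality. It has the numerals $\bar n$ as constants, and a relation symbol for each arithmetical formula. These symbols include $\mathrm{Nat}(x)$ (for $x=x$), $\mathrm{Suc}(x,y)$ and $\prec$. The other relation symbols are
$$D(x),\qquad x\sqsubset y,\qquad u\sim_b v,\qquad \mathrm{In}(\vec x,y),\qquad\mathrm{Out}(\vec x,y),$$
where $\vec x$ has length 1 or 2.

*Clauses* are defined inductively. If $\vec E$ is a finite list of atoms and $\vec\varphi$ is a finite list of clauses, either possibly empty, then
$$[\vec x;\vec E;\vec\varphi]\ :=\ \neg\exists\vec x\,\Big(\bigwedge\vec E\wedge\bigwedge\vec\varphi\Big)$$
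is a clause. Its *level* is $1+\max_j\operatorname{level}(\varphi_j)$, where $\max\emptyset=0$. We write $\neg\varphi$ for $[\,;\,;\varphi]$. Every formula is equivalent to a clause.

A formula $\forall\vec x\,(\vec E\to\bigvee_j\exists\vec y_j(\vec E_j\wedge\vec\psi_j))$ always stands for the clause $[\vec x;\vec E;([\vec y_j;\vec E_j;\vec\psi_j])_j]$. For a clause $A(\vec x,w)$, possibly with parameters, define
$$Q_A(y):\quad\forall\vec x\Big(\vec x\sqsubset y\to\exists w\big(w\sqsubset y\wedge\mathrm{In}(\vec x,y)\wedge A(\vec x,w)\big)\vee\big(\mathrm{Out}(\vec x,y)\wedge[w;\,;A(\vec x,w)]\big)\Big),$$
$$R(y):\quad\forall b\,u\Big(\bar0\sqsubset b\wedge b\sqsubset y\wedge b\sqsubset u\to\exists v\,(v\sqsubset y\wedge u\sim_bv\wedge v\sim_bu)\Big).$$

The theory $U$ consists of the following axioms, universally closed.

* **(U1)** All true $\vec E\to\bigvee_j\exists\vec y_j\,\vec E_j$ built from arithmetical atoms, where $\vec E$ contains $\mathrm{Nat}(x)$ for each free variable $x$.
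* **(U2)** $x\sqsubset y\wedge y\sqsubset z\to x\sqsubset z$, and $\mathrm{Nat}(x)\wedge z\sqsubset y\to x\sqsubset y$.
* **(U3)** $\exists x\,(\mathrm{Nat}(x)\wedge D(x))$, and $D(x)\to\exists y\,(\mathrm{Nat}(y)\wedge D(y)\wedge y\prec x)$.
* **(U4)** $\mathrm{In}(\vec x,y)\wedge\mathrm{Out}(\vec x,y)\to\bot$.
* **(U5)** $\exists y\,(\vec p\sqsubset y\wedge Q_A(y)\wedge R(y))$, for each $A$ and each list $\vec p$ of variables containing its parameters.
* **(U6)** $u\sim_bv\wedge c\sqsubset b\wedge\mathrm{In}(c,u)\to\mathrm{In}(c,v)$.
* **(U7)** For each clause $\varphi(n)$ with parameters $\vec p$, the induction axiom $[\vec p,n;\mathrm{Nat}(n);\varphi(\bar0),\mathrm{Step},\neg\varphi(n)]$, where
$$\mathrm{Step}=[m,m';\mathrm{Nat}(m),\mathrm{Nat}(m'),\mathrm{Suc}(m,m');\varphi(m),\neg\varphi(m')].$$

For $T=\mathsf{ZFC}^-$, omit $\sim$, $R(y)$ and (U6).

**Lemma 2.** If $T$ proves that $\prec$ is well-founded, then $U$ has no model.

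*Proof.* Suppose $\mathcal M\models U$. "Definable" will mean definable in $\mathcal M$ with parameters. By (U4) and (U5), for any definable $A(\vec x,w)$ and any $\vec p$ there is $y\sqsupset\vec p$ such that
$$\mathrm{In}(\vec x,y)\iff\exists w\,A(\vec x,w)\iff\exists w\sqsubset y\;A(\vec x,w)\qquad\text{for all }\vec x\sqsubset y.\tag{1}$$

Call a class or relation *bounded* if its field lies in $\{x:x\sqsubset b\}$ for some $b$. By (1) and (U2), finite unions of bounded classes are bounded, and $\mathrm{Nat}$ is bounded.

Say that $x$ is a *member* of $y$ if $x\sqsubset y\wedge\mathrm{In}(x,y)$. Each class $\{x:x\sqsubset b\}$ is closed under members. By (1), every bounded definable class is the class of members of some element. Bounded definable binary relations are likewise coded by elements, so we can quantify over them.

*Well-founded elements.* Call $z$ *bad* if every member of $z$ has a member that is also a member of $z$. Let $\mathrm{WF}$ be the class of elements that are members of no bad element.

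If $x$ is a member of a bad $z$, then so is some member of $x$. Conversely, suppose a member $x'$ of $x$ is a member of a bad $z$. Take $b\sqsupset x$, and add to $z$ all elements $\sqsubset b$ that have $x'$ as a member. The result is bad and has $x$ as a member. Thus $x\in\mathrm{WF}$ if and only if all members of $x$ are in $\mathrm{WF}$.

Every nonempty definable $X\subseteq\mathrm{WF}$ has an element with no member in $X$. Otherwise a nonempty class $X\cap\{x:x\sqsubset b\}$ would give a bad element.

*Extensionality.* Let $\approx$ be the union of all bounded definable bisimulations for the member relation. It is a definable bisimulation. It contains every definable bisimulation, since these can be restricted to the classes $\{x:x\sqsubset b\}$. It follows that $\approx$ is an equivalence relation, and that $x\approx y$ exactly when $x$ and $y$ have the same members up to $\approx$.

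Let $W=\mathrm{WF}/{\approx}$, with the induced membership. Then $W$ satisfies Extensionality and Foundation. Moreover:

> (2) A definable subclass of $W$ is a set of $W$ if and only if, for some $b$, each of its elements has a representative $\sqsubset b$.

Pairing, Union and Separation follow from (2). Collection follows from (1) and (2). Both schemes hold for all formulas of $\mathcal M$.

*Natural numbers.* Axiom (U1) includes the Tarski conditions for the arithmetical symbols. So $\mathrm{Nat}$, modulo numerical equality, is a model of true arithmetic in which each symbol agrees with its defining formula.

Using (U7), with bounded relations as approximations, define $f:\mathrm{Nat}\to W$ by $f(0)=\emptyset$ and $f(n+1)=f(n)\cup\{f(n)\}$. Its range is a set by (1) and (2). The range is inductive and, by (U7), is contained in every inductive set. Hence $W$ satisfies Infinity, and by further inductions $f$ induces an isomorphism onto the arithmetic of $W$.

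*Power Set, when $T=\mathsf{ZFC}$.* Given $a\in\mathrm{WF}$, choose $b\sqsupset a,\bar0$, and choose $y\sqsupset b$ satisfying $R(y)$. For each $u$, the class
$$X_u=\{[c]:c\in\mathrm{WF},\ c\sqsubset b,\ \mathrm{In}(c,u)\}$$
is a set of $W$. By (1), every subset of $[a]$ in $W$ equals $X_u$ for some $u\sqsupset b$. By $R(y)$ and (U6), it then equals $X_v$ for some $v\sqsubset y$. By (1), the sets $X_v$ with $v\sqsubset y$ have representatives below a common bound. So the power set of $[a]$ exists by (2).

Thus $W$ satisfies ZF, or ZF without Power Set but with Collection, and so $L^W\models T$. Therefore $L^W$ contains a rank function for $\prec$. But by (U3), the image of $D\cap\mathrm{Nat}$ under $f$ is a nonempty set of $W$ with no $\prec$-minimal element. This is a contradiction. ∎

## 5. Proofs labelled by points

### Plain proofs

Plain proofs are built from axioms of $U$ and from hypotheses, which are atoms or clauses, by two rules. Let $\varphi=[\vec x;\vec E;\vec\varphi]$.

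* **Call.** If $t$ proves $\varphi$, $\vec u$ are terms, $\vec d$ prove $\vec E(\vec u)$, and $\vec s$ prove $\vec\varphi(\vec u)$, then $t(\vec u;\vec d;\vec s)$ is a proof of contradiction. Its *head* is $t$.
* **Abstraction.** If $c$ is a call from hypotheses $\vec e:\vec E$ and $\vec a:\vec\varphi$, and possibly others, then $\lambda\vec x\,\vec e\,\vec a.\,c$ proves $\varphi$. It discharges $\vec e$ and $\vec a$, with the usual eigenvariable condition on $\vec x$.

A proof is *closed* if it has no free variables and no open hypotheses.

**Lemma 3.** If $U$ has no model, there is a closed plain call.

*Proof.* Suppose not. Free variables can be replaced by $\bar0$, so there is no call from $U$ alone. Starting from $\Gamma=U$, we enlarge $\Gamma$ while preserving the property that there is no call from $\Gamma$.

Suppose $[\vec x;\vec E;\vec\varphi]\in\Gamma$ and $\vec E(\vec u)\subseteq\Gamma$. Then some $\varphi_j(\vec u)=[\vec z;\vec E';\vec\psi]$ has no proof from $\Gamma$. We may therefore add $\vec E'$ and $\vec\psi$, with fresh variables $\vec z$. Treat all such situations in $\omega$ stages.

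On the set of terms, declare an atom true if it belongs to the final $\Gamma$. By induction on level, every clause in $\Gamma$ is true: whenever $\vec E(\vec u)$ holds, the chosen $\varphi_j(\vec u)$ is false. This is a model of $U$. ∎

### Labelled proofs

Fix a pattern $X$ and a finite set $\mathsf D\subseteq\mathbb N$. The *support* of an expression is the set of points occurring anywhere in it. For a proof, this includes the points in all its formulas. An expression is *below* $\gamma$ if every point of its support is $<\gamma$.

*Terms* are numerals, variables and names. Each free variable carries a point as its label. A *name* is a pair $y=\langle\gamma,A\rangle$, where $A(\vec x,w)$ is a clause below $\gamma$ whose only free variables are the unlabelled placeholders $\vec x,w$. The clause $A$ may itself contain names. Names are closed terms, and we put $|y|=\gamma$.

Every proof $t$ of a clause will have an *anchor*, which is a point. If the clause has level $\ell$, we call $t$ **available at $\gamma$** when
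$$t\text{ is below }\gamma\qquad\text{and}\qquad\operatorname{anchor}(t)<_\ell\gamma .$$

Labelled proofs over $X$ are generated as follows.

1. A hypothesis or an axiom, labelled by any point, is a proof. If it is a clause, the label is its anchor.
2. For each name $y=\langle\gamma,A\rangle$ there are proofs $\mathsf q_y$ of $Q_A(y)$ and $\mathsf r_y$ of $R(y)$, with anchor $\gamma$. In the link-free case omit $\mathsf r_y$.
3. An abstraction $\lambda^\delta\vec x\,\vec e\,\vec a.\,c$ has anchor $\delta$. The variables and hypotheses it binds must have label $\delta$, and **the clause it proves must be below $\delta$**.
4. A call $t(\vec u;\vec d;\vec s)^\gamma$ has a label $\gamma$. The proofs $t$ and $\vec s$ must be available at $\gamma$, and $\vec u,\vec d$ must be below $\gamma$.
5. The following atoms are *evident*, and have the proof $*$:
   * true arithmetical atoms about numerals, and $D(\bar n)$ for $n\in\mathsf D$;
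   * $u\sqsubset y$, when $y$ is a name and $u$ is below $|y|$;
   * $u\sim_bv$, when $b,u,v$ are names, $u$ and $v$ differ only in their points, and there is a link $(|b|;\vec x;\vec y)$ with $x_0=|u|$ and $y_0=|v|$ whose pairs $(x_i,y_i)$ are exactly the pairs of points at corresponding positions in $u$ and $v$.
6. Let $y=\langle\gamma,A\rangle$, and let $\vec u$ be below $\gamma$.
   * If $v$ is below $\gamma$ and $t:A(\vec u,v)$ is available at $\gamma$, then $\mathsf{in}(v,t)$ proves $\mathrm{In}(\vec u,y)$.
   * If $t:[w;\,;A(\vec u,w)]$ is available at $\gamma$, then $\mathsf{out}(t)$ proves $\mathrm{Out}(\vec u,y)$.

Rule 6 is what handles impredicativity. The proof stored inside a membership atom must be available at $|y|$, not at the place where the atom is used. Atoms therefore cost no level, however complicated $A$ is.

A *$\mathsf D$-state* over a diagram is a closed call whose label is the top.

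**Lemma 4.**

(i) A homomorphism sends labelled proofs to labelled proofs, and preserves availability.

(ii) Suppose some free variables and open hypotheses of a proof have label $\delta$. Substitute closed terms for these variables, and closed proofs of the resulting formulas for these hypotheses. If everything substituted is below $\delta$, and the substituted proofs of clauses are available at $\delta$, then the result is a labelled proof.

(iii) A closed call over a diagram $P$ with label $\gamma<\top$ is a state over $P|\gamma$.

*Proof.* (i) Every side condition is an equality of expressions, a positive assertion about the relations and links, or a condition not involving points.

(ii) Consider a condition "$Z$ is below $\gamma$". If the substitution changes $Z$, then $\delta$ occurred in $Z$. So $\delta<\gamma$, and the new points are also $<\gamma$. If a replaced hypothesis of level $\ell$ was available at $\gamma$, its replacement $s$ satisfies $\operatorname{anchor}(s)<_\ell\delta<_\ell\gamma$. No other side condition is affected.

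(iii) The components of the call are below $\gamma$, and the entries of any link they use belong to their support. ∎

**Lemma 5.** If $U$ has no model, there are $N$ and a step $S_{N+1}\to P_0$ such that $P_0$ carries a $\mathsf D$-state for every $\mathsf D$.

*Proof.* Take a closed plain call from Lemma 3, and let $N$ bound the levels in it. Read it from left to right, assigning successive points of a chain $\alpha_0<_N\alpha_1<_N\dots<_N\alpha_n$. Label an axiom when it is read, an abstraction when it begins, and a call when it ends. Bound variables and hypotheses take the label of their abstraction.

Every side condition now requires only that an earlier point be $<_\ell$ a later one, for some $\ell\le N$. So we have a state over $P_0=S_{N+1}[\alpha,N,n]$. ∎

## 6. The reduction lemma

**Lemma 6.** Let $\mathsf D\subseteq\mathsf D'$ be nonempty finite sets such that each element of $\mathsf D$ has a $\prec$-predecessor in $\mathsf D'$. If $P$ carries a $\mathsf D$-state, then some $Q$ with $P\to^+Q$ carries a $\mathsf D'$-state.

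*Proof.* Let the state be $t(\vec u;\vec d;\vec s)^\top$. It is also a $\mathsf D'$-state, and its components are closed expressions over $P^\circ$. Since they are closed, $t$ is not a hypothesis, and each $d_i$ comes from rule 5 or rule 6.

Let $t$ have anchor $\alpha$ and prove a clause of level $k+1$. Then $\alpha<_{k+1}\top$, and the proofs $\vec s$ have level at most $k$. In $P[\alpha,k,n]$ the following hold for $i<j\le n$:

> (★) All points of $h_i(P^\circ)$ are $<\alpha_j$, and $\alpha_i<_k\alpha_j$. If $s$ has level at most $k$ and is available at $\top$, then $h_is$ is available at $\alpha_j$.

We identify $P^\circ$ with its copy under $h_0$, so that $\alpha_0=\alpha$. Expressions below $\alpha$ are fixed by every $h_i$. By Lemma 4(iii), it suffices to construct a closed call over an expansion. We take $n=3$ except in Case 8.

**Case 1: $t=\lambda^\alpha\vec x\,\vec e\,\vec a.\,c$.** The clause proved by $t$ is below $\alpha$, so $h_1t$ proves the same clause. In $h_1c$, the variables $\vec x$ and hypotheses $\vec e,\vec a$ have label $\alpha_1$. By (★), $\vec u$ and $\vec d$ are below $\alpha_1$, and $\vec s$ are available at $\alpha_1$. Substituting them in $h_1c$ gives a closed call, by Lemma 4(ii).

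**Case 2: $t=\mathsf q_y$, where $y=\langle\alpha,A\rangle$.** The atoms $\vec u\sqsubset y$ are evident. So $\vec u$ and the clause $\Phi=[w;\,;A(\vec u,w)]$ are below $\alpha$. Put $y'=h_1y=\langle\alpha_1,A\rangle$. The two arguments $\vec s=(s_+,s_-)$ give
$$h_1s_+:[w;\,w\sqsubset y',\mathrm{In}(\vec u,y');\,A(\vec u,w)],\qquad h_1s_-:[\,;\mathrm{Out}(\vec u,y');\,\Phi].$$
Define
$$K_+=\lambda^{\alpha}w\,a.\ (h_1s_+)\big(w;\,*,\mathsf{in}(w,a);\,a\big)^{\alpha_2}\ :\ \Phi,$$
$$K_-=\lambda^{\alpha}a'.\ (h_1s_-)\big(\,;\mathsf{out}(a');\,a'\big)^{\alpha_2}\ :\ \neg\Phi .$$
Here $w$, $a:A(\vec u,w)$ and $a':\Phi$ have label $\alpha$.

All these clauses have level at most $k=\operatorname{level}(A)+2$. By (★), $a$ and $a'$ are available at both $\alpha_1$ and $\alpha_2$, the atom $w\sqsubset y'$ is evident, and $h_1s_\pm$ are available at $\alpha_2$. Thus $K_\pm$ are labelled proofs. They are available at $\alpha_3$, so $K_-(\,;\,;K_+)^{\alpha_3}$ is a closed call.

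**Case 3: $t$ is (U4).** The proofs $\vec d$ are $\mathsf{in}(v,t_+)$ and $\mathsf{out}(t_-)$, for the same tuple and the same name $y$. Both $t_\pm$ are available at $|y|$, and $v$ is below $|y|$. So $t_-(v;\,;t_+)^{|y|}$ is a closed call over $P$. Since $|y|<\top$, a cut finishes this case.

**Case 4: $t=\mathsf r_y$, where $|y|=\alpha$.** Let the terms be $b,u$, and let $s$ be the single argument. The evident premises show that $b$ and $u$ are names, that $b$ is below $\alpha$, and that $|b|<|u|$. We have
$$h_1s:[v;\ v\sqsubset h_1y,\ h_1u\sim_bv,\ v\sim_bh_1u;\ ].$$
Let $\vec x$ list the support of $u$, with $x_0=|u|$. The expansion contains the links $(|b|;h_1\vec x;\vec x)$ and $(|b|;\vec x;h_1\vec x)$. Also $u$ is below $\alpha_1=|h_1y|$. So all three atoms are evident for $v=u$, and $(h_1s)(u;*,*,*;\,)^{\alpha_2}$ is a closed call.

**Case 5: $t$ is (U6).** The premise $u\sim_bv$ is witnessed by a link $(|b|;\vec x;\vec y)$. The term $c$ is below $|b|$. The proof $d$ of $\mathrm{In}(c,u)$ comes from rule 6, so it is a proof over $P|x_0$.

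Let $P'$ be the lift along this link, with its canonical homomorphisms $\iota:P\to P'$ and $\jmath:P|x_0\to P'$. The identifications give $\jmath u=\iota v$ and $\jmath c=\iota c$. Hence $\jmath d$ proves $\mathrm{In}(\iota c,\iota v)$, and it is below the top of $P'$.

The single argument $s$ gives $\iota s:[\,;\mathrm{In}(\iota c,\iota v);\,]$, available at the top of $P'$. By (★) for $P'$, the call $(\iota s)(\,;\jmath d;\,)^{\alpha_1}$ is a closed call over $P'[\iota\alpha,k,3]$. That diagram is one step from $P$.

**Case 6: $t$ is (U5).** Substitute $\vec u$ for the parameters of $A$, obtaining $A'$, and let $y=\langle\alpha_1,A'\rangle$. By (★), $y$ is a name, the atoms $\vec u\sqsubset y$ are evident, and $\mathsf q_y,\mathsf r_y$ are available at $\alpha_2$. With $s$ the single argument, take $s(y;\vec*\,;\mathsf q_y,\mathsf r_y)^{\alpha_2}$.

**Case 7: $t$ is (U1), (U2) or (U3).** The premises are evident for $\mathsf D$. Hence, for some disjunct $j$ and some numerals $\vec v$, the atoms of that disjunct are evident for $\mathsf D'$. This follows from truth for (U1), from rule 5 for (U2), and from the assumption on $\mathsf D'$ for (U3). Take $s_j(\vec v;\vec*\,;\,)^{\alpha_1}$.

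**Case 8: $t$ is (U7).** The induction variable is instantiated by a numeral $\bar p$. The arguments are $a_0:\varphi(\bar0)$, $s:\mathrm{Step}$ and $s':\neg\varphi(\bar p)$. Take $n=2p+1$. For $1\le m\le p$, let $a_m:\varphi(\bar m)$ be a hypothesis with label $\alpha_m$. Define downwards
$$c_p=s'(\,;\,;a_p)^{\alpha_{p+1}},\qquad c_m=s\big(\bar m,\overline{m+1};\,\vec*\,;\,a_m,\ \lambda^{\alpha_{m+1}}a_{m+1}.\,c_{m+1}\big)^{\alpha_{2p+1-m}}\quad(m<p).$$
The side conditions hold by (★), and $c_0$ is closed. ∎

**Proof of Theorem A(b).** Suppose $T$ proves that $\prec$ is well-founded. Lemmas 2 and 5 give $N$ and $P_0$. Assume that there is no infinite run from $S_{N+1}$. For $P$ reachable from $S_{N+1}$, we prove the following by induction on $o(P)$:

> If $m_0\succ\dots\succ m_j$ and $P$ carries an $\{m_0,\dots,m_j\}$-state, then $m_j$ lies in the well-founded part of $\prec$ and has rank at most $o(P)$.

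Let $m\prec m_j$. Lemma 6 gives an $\{m_0,\dots,m_j,m\}$-state over some $Q$ with $o(Q)<o(P)$. By the induction hypothesis, $m$ lies in the well-founded part and has rank less than $o(P)$. This proves the claim.

The diagram $P_0$ carries an $\{m\}$-state for every $m$. So every $m$ has rank at most $o(P_0)<o(S_{N+1})$, and $N+1$ is as required. ∎

In particular, ZFC proves that termination from all $S_N$ implies $\mathrm{Con}(\mathsf{ZFC})$. So ZFC proves termination from each single $S_N$ but, if consistent, does not prove termination from all of them.

## 7. The Bashicu Matrix System

A *matrix* is a finite sequence of columns of natural numbers, all of the same height. Rows are numbered from $0$. The *$m$-parent* of a column is the last earlier column that has a smaller entry in row $m$ and, if $m>0$, is an $(m-1)$-ancestor of it. The *$m$-ancestors* are obtained by iterating the $m$-parent.

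Let $C$ be the last column of $M$. If $C$ has no parent, $M[n]$ is $M$ without $C$. Otherwise let $m_0$ be the largest row in which $C$ has a parent $\rho$. Write $M=G+B_0+(C)$, where $B_0$ begins with $\rho$, and put
$$M[n]=G+B_0+B_1+\dots+B_n .$$
The block $B_i$ is obtained from $B_0$ as follows: for each $m<m_0$, add $i\,(C(m)-\rho(m))$ to row $m$ of $\rho$ and of every column having $\rho$ as an $m$-ancestor. Zero rows at the bottom are deleted. Let $\rho_i$ be the first column of $B_i$.

BMS is the closure under these expansions of the $N$-row matrices $M_N=((0,\dots,0),(1,\dots,1))$, ordered lexicographically. Hunter [6, Corollary 2.4 and Theorem 2.7] proves that it is a well-order, and that the matrices below a nonempty $M$ are exactly its iterated expansions. Lemma 2.5(i)–(iv) of [6] gives:

* **(H1)** The natural bijection $G+B_0\to G+B_i$ preserves and reflects $m$-ancestry for every $m$.
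* **(H2)** For $m<m_0$, a column of $B_0$ is an $m$-ancestor of $C$ if and only if its copy in $B_i$ is an $m$-ancestor of $\rho_{i+1}$.
* **(H3)** Every parent of a column of $B_i$ other than $\rho_i$ lies in $G+B_i$.

**Theorem B.** The order type of BMS is $|\mathbf Z_2|$.

*Proof.* Work in the link-free system. For nonempty $M$, let $\Delta M$ be the diagram whose points are the columns, ordered from left to right, with $x<_{m+1}y$ when $x$ is an $m$-ancestor of $y$. Then $\Delta M_N=S_N$. Let $\|M\|$ be the order type of the matrices below $M$. The $M_N$ are increasing and cofinal, so by Theorem A it suffices to show $\sup_N\|M_N\|=\sup_No^-(S_N)$.

*Expansions agree.* We first note that, for $m\ge m_0$, any $m$-parent of $\rho_i$ lies in $G$. It suffices to treat $m=m_0$. By repeated use of (H2), the candidates outside $G$ are copies of candidates in $B_0$ for the $m_0$-parent of $C$. None of those has a smaller entry than $\rho$ in row $m_0$, and that row is copied unchanged.

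Together with (H1)–(H3), this accounts for every parent in $M[n]$. Also, for $m<m_0$, an $m$-ancestor of $C$ in $G$ is an $m$-ancestor of $\rho$, and hence of every $\rho_i$. Therefore, as patterns,
$$\Delta(M[n])=\big((\Delta M)[\rho,m_0,n+1]\big)^\circ.\tag{3}$$

*Upper bound.* By (3), or by a single cut if $C$ has no parent, $\Delta M\to^+\Delta(M[n])$ whenever $M[n]$ is nonempty. By induction, $\|M\|\le1+o^-(\Delta M)$.

*Lower bound.* We show by induction on $M$ that if there is a homomorphism $P\to\Delta M$, then $o^-(P)\le\|M\|$. Note that $M[0]$ is $M$ without its last column. So we may assume that the top goes to the last column, and then every cut of $P$ maps into $\Delta(M[0])$. It remains to map each expansion $P[\alpha,k,n]$ into the diagram of a matrix below $M$.

Let $M'\le M$ be least such that some homomorphism $g:P^\circ\to(\Delta M')^\circ$ satisfies
$$g\alpha<_{k+1}C,\qquad gx<_mC\ \text{ whenever }m\le k\text{ and }x<_m\top,$$
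where $C$ is the last column of $M'$. Such a matrix exists, since $M$ qualifies. Let $m_0,\rho,G,B_0$ refer to $M'$. Then $m_0\ge k$.

Suppose $g\alpha\ne\rho$. We check that the smaller matrix $G+B_0+(\rho_1)$, an initial segment of $M'[1]$, qualifies with the same $g$. By (3), all relations $x<_mC$ with $m\le m_0$ pass to $\rho_1$. This covers every requirement except $g\alpha<_{k+1}\rho_1$ when $k=m_0$. In that case $g\alpha$ is an $m_0$-ancestor of $\rho$, and hence of $\rho_1$ by (H1). This contradicts the minimality of $M'$.

So $g\alpha=\rho$. By (3), the map $h_ix\mapsto h_i(gx)$, $\alpha_n\mapsto\rho_n$ is a homomorphism from $P[\alpha,k,n]$ into $\Delta(M'[n])$, and $M'[n]<M$. This completes the induction.

Thus $o^-(S_N)\le\|M_N\|\le1+o^-(S_N)$. Both suprema are infinite, so they are equal. ∎

## References

1. T. Arai, *An ordinal analysis of $\Pi_N$-Collection*, arXiv:2311.12459.
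2. T. Arai, *Lifting proof theory to the countable ordinals: Zermelo–Fraenkel set theory*, J. Symb. Logic 79 (2014); arXiv:1101.5660.
3. S. Berardi, M. Bezem and T. Coquand, *On the computational content of the axiom of choice*, J. Symb. Logic 63 (1998).
4. T. J. Carlson, *Elementary patterns of resemblance*, Ann. Pure Appl. Logic 108 (2001).
5. H. Friedman, *The consistency of classical set theory relative to a set theory with intuitionistic logic*, J. Symb. Logic 38 (1973).
6. R. Hunter, *Well-orderedness of the Bashicu Matrix System*, arXiv:2307.04606.
7. J.-L. Krivine, *Typed lambda-calculus in classical Zermelo–Fraenkel set theory*, Arch. Math. Logic 40 (2001).
8. M. Rathjen, *An ordinal analysis of parameter free $\Pi^1_2$-comprehension*, Arch. Math. Logic 44 (2005).
9. M. Rathjen, *Relativized ordinal analysis: the case of Power Kripke–Platek set theory*, Ann. Pure Appl. Logic 165 (2014).
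10. S. G. Simpson, *Subsystems of Second Order Arithmetic*, 2nd ed., Cambridge University Press, 2009.
11. D. Taranovsky, *Ordinal notation*, web.mit.edu/dmytro/www/other/OrdinalNotation.htm.
12. H. Towsner, *Proofs that modify proofs*, arXiv:2403.17922.
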